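\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\defi}{\mathrm{def}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\Joined}{\mathsf{Joined}}
\newcommand{\Cut}{\mathsf{Cut}}
\newcommand{\Open}{\mathsf{Open}}
\newcommand{\Other}{\mathsf{Other}}
\newcommand{\lo}{\mathsf{lo}}
\newcommand{\hi}{\mathsf{hi}}

\title{Lower Bounds for Adaptive Tolerant Monotonicity Testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study \emph{adaptive} algorithms that estimate the distance of a function $f:\bits^n\to\bits$ to monotonicity within additive error $\epsilon$, a task also known as tolerant monotonicity testing. Ordinary monotonicity testing takes $O(n/\epsilon)$ queries. For the tolerant version, super-polynomial lower bounds are known against non-adaptive algorithms (Pallavoor, Raskhodnikova, and Waingarten, SODA'20; Chen, De, Li, Nadimpalli, and Servedio, SODA'24). Can adaptivity bring the complexity down to $\poly(n,1/\epsilon)$?

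\smallskip
We show that it cannot: every adaptive algorithm needs $2^{\Omega(\min\{n,\,\epsilon^{-1/11}\})}$ queries. To our knowledge, this is the first super-polynomial adaptive lower bound for the problem. For $\epsilon\le n^{-11}$ it shows that reading the whole truth table is optimal up to the constant in the exponent. We obtain similar bounds for tolerant unateness testing and for local monotonicity correction.

\smallskip
The proof builds on a coupling idea of Azarmehr, Behnezhad, Ghafari, and Sudan (2025) for local matching algorithms: dummy vertices make long walks useless, and a short walk is useful only if it takes many unlikely steps. We run such a coupling backwards, which lets it handle adaptive queries. We then route the hard graph through the hypercube along Feistel networks, so that the distance to monotonicity counts the vertices missed by a maximum matching.
\end{abstract}

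\section{Introduction}

Monotonicity testing, introduced by Goldreich, Goldwasser, Lehman, Ron, and Samorodnitsky \cite{GGLRS}, is one of the basic problems of property testing. Given query access to $f:\bits^n\to\bits$, a tester must accept if $f$ is monotone and reject if it is $\epsilon$-far from monotone. The original tester makes $O(n/\epsilon)$ queries, and Khot, Minzer, and Safra \cite{KMS} gave one with $\widetilde O(\sqrt n/\epsilon^2)$ queries. For constant $\epsilon$, a sequence of adaptive lower bounds \cite{BB,CWX,CCCPS} has reached $n^{1/2-o(1)}$.

Much less is known once the tester must also accept functions that are only \emph{close} to monotone. This requirement was formalized by Parnas, Ron, and Rubinfeld \cite{PRR}.

\paragraph{Tolerant testing:} Let $\dist(f)$ be the smallest fraction of values of $f$ that must be changed to make it monotone. An $(\epsilon_1,\epsilon_2)$-tolerant tester distinguishes $\dist(f)\le\epsilon_1$ from $\dist(f)\ge\epsilon_2$ with probability at least $2/3$. Up to constant factors in $\epsilon$ and logarithmic factors in the query complexity, tolerant testing for all thresholds with $\epsilon_2-\epsilon_1=\epsilon$ is the same as estimating $\dist(f)$ within $\pm\epsilon$.

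\medskip
The best known estimators go through learning and use $2^{\widetilde O(\sqrt n/\epsilon)}$ queries (see Lange and Vasilyan \cite{LV}). With polynomially many queries, one knows only how to approximate $\dist(f)$ within a factor of $\widetilde O(\sqrt n)$ \cite{PRW}, improving on \cite{FR}. Is there a tolerant tester that, like the ordinary ones, makes $\poly(n,1/\epsilon)$ queries?

\subsection{Why the Adaptive Case Matters}

For non-adaptive algorithms the answer is known to be no. Pallavoor, Raskhodnikova, and Waingarten \cite{PRW} proved a $2^{n^{\Omega(1)}}$ lower bound for inverse-polynomial $\epsilon$. Chen, De, Li, Nadimpalli, and Servedio \cite{CDLNS} proved a lower bound of $2^{\Omega(n^{1/4}/\sqrt\epsilon)}$ for $\epsilon\ge1/\sqrt n$, which covers constant $\epsilon$ as well. Both papers leave adaptive algorithms open, and to our knowledge all adaptive lower bounds so far are polynomial in $n$ and $1/\epsilon$.

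This gap is not a formality. Distance to monotonicity is a maximum matching size \cite{FLNRRS}, a connection that drives algorithms in several models \cite{LRV,ABCGLR}. For matchings, Azarmehr, Behnezhad, Ghafari, and Sudan \cite{ABGS} showed that adaptive local algorithms are super-polynomially more efficient than non-adaptive ones. One could hope for a similar saving in tolerant testing.

\paragraph{Comparison with juntas:} The analogous question for $k$-juntas was settled by Chen and Patel \cite{CP}. They ruled out $\poly(k,1/\epsilon)$-query adaptive tolerant testers through a quasi-polynomial lower bound of $k^{\Omega(\log(1/\epsilon))}$.

\subsection{Our Main Contribution}

We rule out $\poly(n,1/\epsilon)$-query tolerant monotonicity testers, with an exponential bound.

\begin{theorem}\label{thm:main}
For all sufficiently large $n$ and all sufficiently small $\epsilon>0$, any (possibly randomized and adaptive) algorithm that, given query access to $f:\bits^n\to\bits$, estimates $\dist(f)$ within $\pm\epsilon$ with probability at least $2/3$, requires
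\[
2^{\Omega(\min\{n,\ \epsilon^{-1/11}\})}
\]
queries. The same bound holds for $(\epsilon_1,\epsilon_2)$-tolerant testing, for some thresholds with $\epsilon_2-\epsilon_1\ge\epsilon$.
\end{theorem}

For $\epsilon\le n^{-11}$, Theorem~\ref{thm:main} determines the query complexity to be $2^{\Theta(n)}$, whereas ordinary testing with $\epsilon=n^{-11}$ takes $\poly(n)$ queries. The bound is super-polynomial in $n$ already for $\epsilon=o(\log^{-11}n)$. We derive similar bounds for unateness (Theorem~\ref{thm:unate}) and for local correctors (Theorem~\ref{thm:corrector}).

We have not optimized the constant $11$. Theorem~\ref{thm:main} gives no new bound for constant $\epsilon$, and it does not rule out a constant-factor approximation of $\dist(f)$. Both of these questions remain open for adaptive algorithms.

\subsection{Perspective: The Need for a Different Kind of Instance}

The hard functions of \cite{PRW,CDLNS} hide their violations along a secret set of variables. A non-adaptive algorithm rarely moves far in those variables while keeping the others under control. An adaptive algorithm can first search for the secret variables, so these functions do not seem to help against it.

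Strong adaptive lower bounds do exist for matchings in general graphs. Behnezhad, Roghani, and Rubinstein \cite{BRR} showed that a $(1-\epsilon)$-approximation takes $\Delta^{\Omega(1/\epsilon)}$ local queries in graphs of maximum degree $\Delta$, which is tight for bipartite graphs \cite{CR}. Their instances, however, are random graphs with meaningless vertex names. The hypercube is a fixed graph, full of short cycles and known to the tester. If we draw the edges of a hard graph as paths in the hypercube, the tester can query the middle of any path, and we must show that this gives it no advantage.

\paragraph{Our technique and what it borrows:} Our starting point is the coupling argument of \cite{ABGS} for the instance of Kuhn, Moscibroda, and Wattenhofer \cite{KMW}. It has three parts: the explored subgraph is acyclic, dummy vertices make a long walk forget its origin, and a walk that reveals its origin must take many unlikely steps. We follow this plan. The layout of our graph, a long path of clusters with a separate family of dummy vertices for each level, comes from \cite{BRR}. Filling unused parts of the cube with values that are equally bad for all monotone functions is in the spirit of the erasures of \cite{PRW}. We also use one theorem from cryptography as a black box, the indifferentiability of the Feistel construction \cite{HKT,CHKPST}. What we add is a version of the graph that lives on an independently chosen host, a backward coupling that analyzes it against adaptive queries, and the embedding into the hypercube.

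\section{Technical Overview}

The \emph{deficiency} of a graph is the number of vertices missed by a maximum matching. We build two distributions over bipartite graphs with $2^{\Theta(k)}$ vertices and degree $\poly(k)$, whose deficiencies differ by an $\Omega(1/k)$ fraction of the vertices. We then turn each graph into a function of $O(k)$ variables whose distance to monotonicity is $1/2$ minus the rescaled deficiency.

Every vertex has one of $2k$ hidden types, arranged on the path
\[
1,\ 2,\ \dots,\ k,\ -k,\ \dots,\ -2,\ -1 .
\]
The absolute value of a type is its \emph{level}, and only level $1$ is visible. Most edges join vertices of the same type, while a few join consecutive types. We delete the left vertices at one end of the path and the right vertices at the other. A near-perfect matching must then shift by one step along the entire path. This is possible in the world $\Joined$. It is impossible in the world $\Cut$, where the link between $k$ and $-k$ is missing.

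\paragraph{Step 1: Protecting from long walks.} To notice the missing link, an algorithm must relate level $k$ to the visible level $1$. A long enough walk would do this in $\poly(k)$ steps. We therefore make each vertex a \emph{dummy of level $j$} with probability about $\gamma=\Theta(1/k^2)$, for each $j\geq 2$. Such a vertex does not distinguish among the types of level at least $j$, so a walk through it forgets everything about those levels. Dummies are too few to close the gap in deficiency.

\paragraph{Step 2 (main challenge): Handling adaptivity.} The analysis of \cite{ABGS} takes a union bound over the paths of a query tree that is fixed in advance. An adaptive algorithm can instead learn to avoid the dummies of low levels. We handle this by evaluating types lazily, from the queried vertex back toward the root. Revealing a vertex asks a level-$1$ question about it. A level-$j$ question is usually passed to the parent unchanged. It dies at a dummy with probability $\gamma$, and it spawns a level-$(j+1)$ question with probability at most $\theta=\gamma/2$. Since no question is evaluated twice, the expected number of spawned questions halves from each level to the next, whatever the algorithm does. The two worlds differ only at level $k$.

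\paragraph{Step 3: Moving to the hypercube.} Our graph is a subgraph of a \emph{host} given by $\poly(k)$ permutations that are independent of the types. We take these to be Feistel networks. A Feistel network can be run one bit at a time, so each edge becomes a walk of length $O(k)$ in the hypercube. With $O(\log k)$ more variables, these walks become disjoint zigzag paths with no other relevant comparabilities. Subdividing edges in this way preserves the deficiency.

\paragraph{Putting things together.} A query to the function is answered by evaluating one Feistel network from the middle outward and inspecting one edge. By indifferentiability, this is no more useful than polynomially many queries to a host made of truly random permutations. In such a host the algorithm sees a forest, and Step 2 applies.

\paragraph{Paper Organization.} Section~\ref{sec:prelim} fixes notation and states the theorem on Feistel networks. Section~\ref{sec:construction} gives the construction, and Section~\ref{sec:lb} proves Theorem~\ref{thm:main}. Sections~\ref{sec:unate} and~\ref{sec:corrector} treat unateness and local correction.

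\section{Preliminaries}\label{sec:prelim}

For strings $x,y$ we write $x\preceq y$ if $x_i\le y_i$ for all $i$. We write $|x|$ for the Hamming weight of $x$, and $x_{-i}$ for $x$ with coordinate $i$ removed. A function is \emph{monotone} if $x\preceq y$ implies $f(x)\le f(y)$. It is \emph{unate} if, in each variable, it is either non-decreasing or non-increasing.

Graphs may have parallel edges. We write $\mu(G)$ for the maximum matching size and $\defi(G)=|V(G)|-2\mu(G)$ for the deficiency. In a bipartite graph, $\mu(G)$ equals both the minimum size of a vertex cover and the maximum value of a fractional matching. The next two facts are standard and are proved in Appendix~\ref{app}.

\begin{claim}\label{clm:subdivide}
Replacing an edge by a path with an even number of new inner vertices does not change the deficiency.
\end{claim}

\begin{claim}\label{clm:pad}
Adding variables on which a function does not depend changes neither its distance to monotonicity nor its distance to unateness.
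\end{claim}

An \emph{antichain code} for $M$ symbols assigns them distinct strings of weight $\lfloor r/2\rfloor$ in $\bits^r$, where $r\ge2$. Since $\binom r{\lfloor r/2\rfloor}\ge2^r/(r+1)$, we can take $2^r=O(M\log M)$. Distinct codewords are incomparable. The all-zero string $\bot$ and the all-one string $\top$ are not codewords.

\begin{definition}[Feistel network]\label{def:feistel}
Let $F=(F_1,\dots,F_{14})$ be functions from $\bits^k$ to $\bits^k$. The permutation $\Psi_F$ of $\bits^{2k}$ maps $(x_0,x_1)$ to $(x_{14},x_{15})$, where $x_{r+1}=x_{r-1}\oplus F_r(x_r)$ for $1\le r\le14$.
\end{definition}

If the $F_r$ are independent and uniformly random, then $\Psi_F(w)$ and $\Psi_F^{-1}(w)$ are each uniform for every fixed $w$, because two rounds already give a uniform pair. We use the following much stronger property, which is information-theoretic.

\begin{theorem}[Indifferentiability \cite{HKT,CHKPST}]\label{thm:feistel}
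There is an absolute constant $C\ge1$ such that for all $k,q\ge1$ there is a randomized, stateful algorithm $\mathsf S$ with the following properties. It has oracle access to a permutation $P$ of $\bits^{2k}$ and its inverse, and it answers up to $q$ queries of the form ``what is $F_r(x)$?'' using at most $Cq^C$ oracle queries. For every computationally unbounded algorithm $\mathcal D$ that makes at most $q$ queries in total,
\[
\Big|\Pr\big[\mathcal D^{\Psi_F^{\pm1},\,F}=1\big]-\Pr\big[\mathcal D^{P^{\pm1},\,\mathsf S^P}=1\big]\Big|\le Cq^C2^{-k},
\]
where $F$ and $P$ are uniformly random.
\end{theorem}

\section{The Construction}\label{sec:construction}

We first define the types and the hard graph, and compute its deficiency in the two worlds. We then embed it in the hypercube and define the hard function. Throughout, $k$ is a sufficiently large integer and
\[
N=2^{2k},\qquad \gamma=\frac1{1000k^2},\qquad \theta=\frac\gamma2,\qquad D=10^{10}k^5 .
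\]

\subsection{The Blueprint: Types and Shifts}

Let $\Sigma=\{\pm1,\dots,\pm k\}$ be the set of \emph{types}. The \emph{level} of a type is its absolute value. The \emph{successor} of a type is the next one in the order $1,2,\dots,k,-k,\dots,-2,-1$. For $j\in[k]\cup\{\infty\}$, the \emph{truncation} $x|_j$ equals $x$ if the level of $x$ is at most $j$, and equals a special symbol $*$ otherwise. We set $*|_j=*$.

\begin{definition}[Shifts]\label{def:shift}
For $t<k$, the permutation $S_t$ of $\Sigma$ exchanges $t$ with $t+1$ and $-t$ with $-(t+1)$, and fixes all other types. The permutation $S_\infty$ is the identity. In the world $\Joined$, the permutation $S_k$ exchanges $k$ with $-k$ and fixes all other types. In the world $\Cut$, it is the identity.
\end{definition}

The choice of $S_k$ is the only difference between the worlds. Every $S_t$ is its own inverse.

\subsection{The Hard Graph}

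The \emph{host} has a left and a right side, each a copy of $\bits^{2k}$. It is specified by permutations $\pi_1,\dots,\pi_D$. For every left vertex $u$ and \emph{color} $c\in[D]$, the host edge $(u,c)$ joins $u$ to the right vertex $\pi_c(u)$. Unless stated otherwise, $\pi_c=\Psi_{F^c}$ for independent, uniformly random $F^1,\dots,F^D$.

\begin{definition}[Labels]\label{def:labels}
All random choices below are independent of each other and of the host.
\begin{enumerate}
\item Each vertex $v$ has a uniform type $x_v\in\Sigma$ and coins $g_v^2,\dots,g_v^k$, each equal to $1$ with probability $\gamma$. Its \emph{dummy level} $d_v$ is the least $j$ with $g_v^j=1$, or $\infty$ if there is none. We call $v$ a \emph{dummy} if $d_v<\infty$. The \emph{profile} of $v$ is $p_v=x_v|_{d_v-1}$, and its \emph{flag} is $p_v|_1=x_v|_1$.
\item For each color $c$, the vertex $v$ has a \emph{port type} $x_{v,c}$. If $p_v\ne*$, then $x_{v,c}=p_v$. Otherwise $x_{v,c}$ is drawn uniformly from the types of level at least $d_v$.
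\item Each host edge $e$ has coins $s_e^1,\dots,s_e^k$, each equal to $1$ with probability $\theta$. We let $t_e$ be the least $j$ with $s_e^j=1$, or $\infty$ if there is none.
\end{enumerate}
\end{definition}

Note that all port types of a non-dummy vertex $v$ equal $x_v$.

\begin{definition}[The graph $G$]\label{def:graph}
A host edge $e$ of color $c$ with endpoints $u,v$ \emph{agrees} if $x_{v,c}=S_{t_e}(x_{u,c})$. Delete the left vertices with flag $-1$ and the right vertices with flag $1$. The graph $G$ consists of the remaining vertices and the agreeing edges between them.
\end{definition}

\begin{claim}\label{clm:cut}
In the world $\Cut$, we have $\defi(G)\ge 3N/(4k)$ with probability $1-o(1)$.
\end{claim}
\begin{proof}
In this world every shift preserves signs, so an edge of $G$ between non-dummies joins types of the same sign. Let $W$ be the set of left vertices of $G$ with negative type and right vertices of $G$ with positive type. Then $W$ together with the dummies covers all edges. Hence $\defi(G)\ge\sum_v\xi_v$, where $v$ ranges over the $2N$ host vertices and
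\[
\xi_v=\mathbf 1[v\in V(G)\setminus W]-\mathbf 1[v\in W]-2\cdot\mathbf 1[v\text{ is a dummy}].
\]
On each side, $k$ types belong to $V(G)\setminus W$ and $k-1$ types belong to $W$. Thus $\E[\xi_v]\ge\frac1{2k}-2k\gamma=\frac{0.498}k$. The $\xi_v$ are independent and bounded, and their sum has mean at least $0.996N/k$. By Hoeffding's inequality, the sum is below $3N/(4k)$ with probability $e^{-\Omega(N/k^2)}$.
\end{proof}

\begin{claim}\label{clm:joined}
In the world $\Joined$, we have $\defi(G)\le N/(4k)$ with probability at least $0.98$.
\end{claim}
\begin{proof}
Call an edge of $G$ \emph{useful} if neither endpoint is a dummy and the type of its right endpoint is the successor of the type of its left endpoint. For each pair of consecutive types, exactly one shift $S_t$ exchanges them. A host edge between non-dummies of these types agrees exactly when $t_e=t$. Give each useful edge $e$ the weight $1/\lambda_{t_e}$, where
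\[
\lambda_t=D\cdot\frac{(1-\gamma)^{k-1}}{2k}\cdot\theta(1-\theta)^{t-1}\ \ge\ \frac{D\theta}{4k}\ \ge\ 10^6k^2 .
\]
Let $L_v$ be the total weight at $v$. Lowering the weights at overloaded vertices gives a fractional matching of value at least $\frac12\sum_vL_v-\sum_v\max(L_v-1,0)$. Therefore
\[
\defi(G)\le\sum_{v\in V(G)}|1-L_v| .
\]

We bound the expected contribution of a host vertex $v$. If $v$ is a dummy, which has probability at most $k\gamma$, it contributes at most $1$. The $D$ host neighbors of $v$ are independent and uniform, so two of them coincide with probability at most $D^2/N$. In that case $v$ contributes at most $D$.

Now condition on a host in which the neighbors of $v$ are distinct, on $v$ being a non-dummy vertex of $G$, and on its type. If $v$ is on the left, its type has a successor, and right vertices of that type are not deleted. The symmetric statement holds if $v$ is on the right. So, for the corresponding index $t$, each host edge at $v$ is useful independently with probability $\lambda_t/D$. Thus $L_v$ has mean $1$ and variance at most $1/\lambda_t$, which gives $\E|1-L_v|\le1/(1000k)$. In total,
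\[
\E[\defi(G)]\le2N\Big(k\gamma+\frac{D^3}N+\frac1{1000k}\Big)\le\frac{0.005N}k ,
\]
and Markov's inequality finishes the proof.
\end{proof}

\subsection{Embedding the Graph in the Hypercube}\label{sec:embed}

We run each Feistel network in place, one bit at a time. Round $r$ XORs $F_r$ of one half of the current string into the other half, and we split it into $k$ steps that each update one bit. This gives $T=14k$ steps. Step $t$ is a permutation of $\bits^{2k}$ that changes at most one coordinate $i_t$, and $i_t$ depends only on $t$. A host edge $e=(u,c)$ thus has a \emph{trajectory}
\[
u=w^0,\ w^1,\ \dots,\ w^T=\pi_c(u).
\]
Because the steps are permutations, the color $c$, the index $t$, and the string $w^t$ determine $e$.

A \emph{signature} is a triple in $\{0,\dots,T+2\}\times\{0,\dots,2k\}\times\bits$, and its first entry is its \emph{time}. The edge $e$ has the signatures
\[
\sigma_0=(0,|w^0|,0),\qquad
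\sigma_t=\big(t,\ |w^t_{-i_t}|,\ w^{t-1}_{i_t}\big)\ \ (1\le t\le T),\qquad
\sigma_{T+1}=(T+1,|w^T|,0).
\]

Fix antichain codes for the $D$ colors and for the $O(k^2)$ signatures. A \emph{point} is a string made of four registers: a $2k$-bit word, a color register, a register for signatures of even time, and a register for signatures of odd time. We write $\langle w;c;\sigma,\sigma'\rangle$ for the point with word $w$, color register $c$, and the signatures $\sigma,\sigma'$ in the registers of their parities. If only one signature is listed, the other signature register holds $\top$. Let $n_k-1$ be the length of a point. Then
\begin{equation}\label{eq:size}
2^{n_k}=O\big(N\cdot k^5\log k\cdot(k^2\log k)^2\big)=O(Nk^9\log^3k),
\qquad n_k=2k+O(\log k).
\end{equation}

\begin{definition}[The embedding]\label{def:embed}
Let $G^*$ be obtained from $G$ by replacing each edge $e$, with color $c$, left endpoint $u$, and right endpoint $v$, by the path
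\[
u,\ \lo_0(e),\ \hi_1(e),\ \lo_1(e),\ \dots,\ \hi_T(e),\ \lo_T(e),\ \hi_{T+1}(e),\ v .
\]
We map the vertices of $G^*$ to two sets of points $X$ and $Y$ as follows, where $\mathbf e_i$ is the $i$-th unit vector.
\[
\begin{array}{lll}
\text{left vertex }u & \langle u;\ \top;\ (0,|u|,0)\rangle & \in Y\\[2pt]
\lo_t(e),\ \ 0\le t\le T & \langle w^t;\ c;\ \sigma_t,\sigma_{t+1}\rangle & \in X\\[2pt]
\hi_t(e),\ \ 1\le t\le T & \langle w^t\vee\mathbf e_{i_t};\ c;\ \sigma_t\rangle & \in Y\\[2pt]
\hi_{T+1}(e) & \langle w^T;\ c;\ \sigma_{T+1}\rangle & \in Y\\[2pt]
\text{right vertex }v & \langle v;\ \bot;\ (T+1,|v|,0),(T+2,0,0)\rangle & \in X
\end{array}
\]
\end{definition}

Each path has $2T+2$ inner vertices, so $\defi(G^*)=\defi(G)$ by Claim~\ref{clm:subdivide}. Every edge of $G^*$ joins $X$ to $Y$. The next claim says that the order of the hypercube recovers exactly these edges.

\begin{claim}\label{clm:embed}
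The map of Definition~\ref{def:embed} is injective. For $x\in X$ and $y\in Y$, we have $x\preceq y$ if and only if $x$ and $y$ are adjacent in $G^*$.
\end{claim}
\begin{proof}
The color and signature registers determine the row of the table and the index $t$. For a vertex of $G$, the word is the vertex itself. For an inner vertex, the point determines the color and one string of the trajectory, and hence the edge. (For $\hi_t(e)$ with $t\le T$, that string is $w^{t-1}$, whose $i_t$-th bit is stored in $\sigma_t$.) This proves injectivity.

A point $y\in Y$ carries one signature $\sigma$, say of time $t$, and a point $x\in X$ carries one signature of each parity. So $x\preceq y$ holds exactly when $x$ also carries $\sigma$, and the word and color register of $x$ are below those of $y$. Adjacent pairs satisfy these conditions by construction. For the converse, assume $x\preceq y$. We use the fact that comparable strings of equal weight are equal.

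If $t=0$, then $y$ is a left vertex $u$ and $x=\lo_0(e')$ for some $e'$. The signature forces the two words to have equal weight. So they are equal, and $u$ is the left endpoint of $e'$.

If $1\le t\le T$, then $y=\hi_t(e)$, and $x$ is $\lo_{t-1}(e')$ or $\lo_t(e')$ for some $e'$ with the same color as $e$. The second entry of $\sigma$ forces the two words to be equal outside coordinate $i_t$. Together with the third entry, this shows that $e$ and $e'$ have the same string $w^{t-1}$. Hence $e'=e$.

If $t=T+1$, then $y=\hi_{T+1}(e)$, and the two words are again equal. Either $x$ is the right endpoint of $e$, or $x=\lo_T(e')$ for an edge $e'$ with the same color and the same string $w^T$. In the latter case $e'=e$.
\end{proof}

\subsection{Final Construction}

One more variable makes all points outside $X\cup Y$ irrelevant.

\begin{definition}[Input distribution]\label{def:function}
In either world, draw $G$ and define $f_G:\bits^{n_k-1}\times\bits\to\bits$ by
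\[
f_G(z,\beta)=\begin{cases}1&\text{if }z\in X,\\0&\text{if }z\in Y,\\1-\beta&\text{otherwise.}\end{cases}
\]
\end{definition}

\begin{claim}\label{clm:distance}
It holds that $\dist(f_G)=\frac12-\defi(G)/2^{n_k}$.
\end{claim}
\begin{proof}
Let $R=2^{n_k-1}-|X|-|Y|$, and let $g$ be monotone. For each of the $R$ points $z\notin X\cup Y$, the function $g$ differs from $f_G$ on at least one of $(z,0)$ and $(z,1)$. For each $\beta$, the points $z\in X\cup Y$ with $g(z,\beta)\ne f_G(z,\beta)$ form a vertex cover of $G^*$, by Claim~\ref{clm:embed}. So $g$ differs from $f_G$ on at least $R+2\mu(G^*)$ inputs.

Conversely, let $K$ be a vertex cover of $G^*$ of size $\mu(G^*)$. Set $g(z,\beta)=1$ if and only if $x\preceq z$ for some $x\in X\setminus K$. This function is monotone. It agrees with $f_G$ when $z\in X\setminus K$, and by Claim~\ref{clm:embed} also when $z\in Y\setminus K$. Since it ignores $\beta$, it differs from $f_G$ on at most $R+2\mu(G^*)$ inputs. Finally, $R+2\mu(G^*)=2^{n_k-1}-\defi(G^*)=2^{n_k-1}-\defi(G)$.
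\end{proof}

\section{Monotonicity Lower Bound}\label{sec:lb}

We have seen that the two worlds give functions at different distances from monotonicity. The following claim says that they are hard to tell apart. Here $C$ is the constant of Theorem~\ref{thm:feistel}.

\begin{claim}\label{clm:indist}
For any adaptive algorithm that makes at most $2^{k/(2C)}$ queries to $f_G$, the acceptance probabilities in the worlds $\Joined$ and $\Cut$ differ by $o(1)$ as $k\to\infty$.
\end{claim}

We postpone the proof and first derive the main theorem.

\begin{lemma}\label{lem:main}
For every sufficiently large $k$, there are thresholds with $\epsilon_2-\epsilon_1=\Omega(k^{-10}\log^{-3}k)$ such that any $(\epsilon_1,\epsilon_2)$-tolerant tester for functions of $n_k$ variables makes more than $2^{k/(2C)}$ queries.
\end{lemma}
\begin{proof}
Let $\eta=N/(4k2^{n_k})$, and set $\epsilon_1=\frac12-3\eta$ and $\epsilon_2=\frac12-\eta$. By \eqref{eq:size}, the gap is as stated. By Claims~\ref{clm:cut}, \ref{clm:joined}, and~\ref{clm:distance}, each of the following holds with probability at least $0.98$: $\dist(f_G)\le\epsilon_1$ in the world $\Cut$, and $\dist(f_G)\ge\epsilon_2$ in the world $\Joined$. So the acceptance probabilities of a tester in the two worlds differ by at least $\frac13-0.04$. Now apply Claim~\ref{clm:indist}.
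\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k=\lfloor\min\{n/3,\ (3\epsilon)^{-1/11}\}\rfloor$. For large $k$ we have $n_k\le3k\le n$, and the gap in Lemma~\ref{lem:main} is at least $k^{-11}\ge3\epsilon$. An estimate within $\pm\epsilon$ therefore gives a tester for these thresholds. Claim~\ref{clm:pad} extends the lower bound from $n_k$ to $n$ variables.
\end{proof}

It remains to prove Claim~\ref{clm:indist}. We first replace the Feistel networks by random permutations (Claim~\ref{clm:ideal}). We then show that the algorithm explores a forest (Claim~\ref{clm:forest}). Finally, we couple the two worlds on this forest (Claims~\ref{clm:local} and~\ref{clm:coupling}).

\begin{definition}[Probing algorithms]
A \emph{probing algorithm} interacts with a host whose $D$ permutations are independent and uniformly random, labeled as in Definition~\ref{def:labels}. A \emph{probe} names a host vertex $u$, on either side, and a color $c$. It returns the other endpoint of the host edge of color $c$ at $u$, the flags of both endpoints, and whether the edge agrees. Probes may be adaptive. Without loss of generality, no host edge is probed twice.
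\end{definition}

\begin{claim}\label{clm:ideal}
Let $\mathcal A$ make at most $Q$ queries to $f_G$. There is a probing algorithm $\mathcal B$ with at most $Q+DC(15Q)^C$ probes such that, in each world, the acceptance probabilities of $\mathcal A$ and $\mathcal B$ differ by at most $DC(15Q)^C2^{-k}$.
\end{claim}
\begin{proof}
We first describe a routine that evaluates $f_G(z,\beta)$ by deciding whether $z$ is in $X$, in $Y$, or in neither. It reads the color and signature registers of $z$.
\begin{itemize}
\item If they fit no row of the table in Definition~\ref{def:embed}, then $z$ is in neither set.
\item If they fit the row of a left or right vertex, the routine compares the signature with the word and looks up the flag of that vertex.
\item Otherwise, $z$ specifies a color $c$ and one string of a trajectory, together with its index. The routine runs the network of color $c$ backward and forward from there, using at most $14$ queries to $F^c$. This gives the whole trajectory and its first string $u$. It checks that $z$ is the point that Definition~\ref{def:embed} would assign to the corresponding inner vertex of $(u,c)$. It then queries $\pi_c(u)$, and looks up the flags of both endpoints and whether the edge agrees.
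\end{itemize}

Fix a world. Consider the algorithm $\mathcal D$ that samples all labels by itself and runs $\mathcal A$ using this routine. It computes the agreement of an edge $(u,c)$ from the labels and the oracle's answer for $\pi_c(u)$. It makes at most $15Q$ queries to the oracles $(\pi_c,F^c)$ of each color, and it accepts with the same probability as $\mathcal A$.

One color at a time, replace $(\pi_c,F^c)$ by a uniformly random permutation $P_c$ and a copy $\mathsf S_c$ of the simulator of Theorem~\ref{thm:feistel}. The oracles of the other colors can be simulated inside the distinguisher. So each replacement changes the acceptance probability by at most $C(15Q)^C2^{-k}$.

After all replacements, let $\mathcal B$ consist of $\mathcal A$, the routine, and the $D$ simulators. Each call of the routine can be served by one probe, and so can each query of a simulator to $P_c^{\pm1}$. Thus $\mathcal B$ is a probing algorithm with the stated number of probes, and its description does not depend on the world.
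\end{proof}

Next we describe what a probing algorithm sees as long as it closes no cycle. We need a way to sample a type different from a given type $b$ without looking at the high levels of $b$ too early. Define $\Other(b)$ as follows. Scan the types in the order $1,-1,2,-2,\dots,k,-k$, skipping $b$. Stop at each one with probability one over the number of remaining candidates, the current one included. The outcome is uniform on $\Sigma\setminus\{b\}$. We implement the scan with one uniform real number in $[0,1]$ per type. The number of remaining candidates during the scan of levels $1,\dots,j$ depends only on $b|_j$. Hence
\begin{equation}\label{eq:causal}
\Other(b)|_j\ \text{ is determined by }b|_j\text{ and the random numbers.}
\end{equation}

A vertex is \emph{seen} if it has been named in a probe or returned by one.

\begin{definition}[Forest process]\label{def:forest}
Every vertex $v$ that the process creates gets fresh coins $g_v^j$, which define $d_v$. It also gets an \emph{entry type} $y_v$, and the profile $p_v=y_v|_{d_v-1}$.

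On a probe $(u,c)$, if $u$ is unseen, it is created as a root with a uniform entry type. The process then creates a child $v$ of $u$, named by a uniformly random unseen vertex of the opposite side. The new edge $e$ gets fresh coins $s_e^j$, which define $t_e$. The entry type of $v$ is computed as follows.
\begin{enumerate}
\item For each $j$, draw $\rho_e^j$ uniformly from the types of level at least $j$. Let $a=p_u$ if $p_u\ne*$, and $a=\rho_e^{d_u}$ otherwise.
\item Let $b=S_{t_e}(a)$.
\item Draw a bit $\chi_e$ that equals $1$ with probability $1/(2k)$. Let $y_v=b$ if $\chi_e=1$. Otherwise let $y_v=\Other(b)$, using fresh random numbers.
\end{enumerate}
The probe returns the name of $v$, the flags $p_u|_1$ and $p_v|_1$, and the agreement bit $\chi_e$.
\end{definition}

This process is a partially observed Markov chain with rewinding, in the sense of \cite{ABGS26}. We call all of its randomness \emph{auxiliary}, except for the coins $g_v^j$ and $s_e^j$.

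\begin{claim}\label{clm:forest}
In each world, the transcript of an algorithm with $q\le N/2$ probes is within total variation distance $2q^2/N$ of its transcript in the forest process.
\end{claim}
\begin{proof}
Sample the host and the labels as the probes arrive. For each seen vertex record $d_v$ and $p_v$, and for each probed edge record $t_e$ and its two port types. Condition on all of this, and consider a new probe $(u,c)$.

The other endpoint is uniform among the at least $N-q$ vertices of the opposite side whose edge of color $c$ has not been probed. At most $q$ vertices of that side are seen. So the probability that some probe returns a seen vertex is at most $q\cdot q/(N-q)\le2q^2/N$.

Suppose the returned vertex $v$ is unseen. Then its name is uniform among the unseen vertices of its side. Given $d_u$ and $p_u$, the port type $x_{u,c}$ is independent of everything recorded, and it is distributed as $a$. By Definition~\ref{def:labels}, the port type $y_v:=x_{v,c}$ is uniform on $\Sigma$, it is independent of $d_v$, $a$, $t_e$, and the past, and it satisfies $p_v=y_v|_{d_v-1}$. Since $S_{t_e}$ is its own inverse, the edge agrees exactly when $y_v=b$, whichever side $u$ is on. Drawing the indicator of this event first and $y_v$ second gives step~3. So the two processes can be coupled to coincide until a probe returns a seen vertex.
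\end{proof}

To couple the worlds, we compute the flags in the forest process while reading few coins. Define the \emph{$j$-view} of a vertex $v$ as follows. If $d_v\le j$, it is the pair $(d_v,p_v)$. Otherwise, it consists of $y_v|_j$ and the fact that $d_v>j$. Since $d_v\ge2$, the $1$-view gives the flag. The next claim shows that the level needed at the parent rises only through an unlikely step.

\begin{claim}\label{clm:local}
Let $e$ join $u$ to its child $v$, and let $j\in[k]$. Put $j'=j+1$ if $t_e=j<k$, and $j'=j$ otherwise. Then $y_v|_j$ is determined by the auxiliary randomness, the value $\min(t_e,j+1)$, and the $j'$-view of $u$. The rule that computes it is the same in both worlds, unless $t_e=j=k$.
\end{claim}
\begin{proof}
First we find $a|_{j'}$. If $d_u\le j'$, the view gives $d_u$ and $p_u$, and hence $a$. If $d_u>j'$, then $a|_{j'}=y_u|_{j'}$, because $a$ can differ from $y_u$ only when both have level at least $d_u$.

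Next we find $b|_j$. If $t_e>j$, the shift moves only types of level above $j$, so $b|_j=a|_j$. If $t_e\le j$, the shift permutes the types of level at most $j'$ and fixes the rest. So $a|_{j'}$ determines $b|_{j'}$, and hence $b|_j$. The definition of $S_k$ is used only when $t_e=j=k$.

Finally, $b|_j$ and the auxiliary randomness determine $y_v|_j$, by \eqref{eq:causal}.
\end{proof}

\begin{claim}\label{clm:coupling}
In the forest process, the transcripts of an adaptive algorithm with $q$ probes in the worlds $\Joined$ and $\Cut$ are within total variation distance $q2^{-k}$.
\end{claim}
\begin{proof}
Fix the randomness of the algorithm. The procedure $\Open(v,j)$ below computes the $j$-view of $v$, and it is correct by Claim~\ref{clm:local}.
\begin{enumerate}
\item If $\Open(v,j)$ has been run before, return the stored result.
\item If $j\ge2$, call $\Open(v,j-1)$. If this shows that $d_v<j$, return. Otherwise read $g_v^j$. If it is $1$, then $d_v=j$ and $p_v=y_v|_{j-1}$ are both known, so return.
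\item If $v$ is a root, then $y_v$ is auxiliary, so return. Otherwise, let $e$ join $v$ to its parent $u$. If the coins $s_e^1,\dots,s_e^{j-1}$ are all $0$, which the calls for lower levels have already determined, read $s_e^j$. Call $\Open(u,j')$ with $j'$ as in Claim~\ref{clm:local}, and compute $y_v|_j$.
\end{enumerate}
We answer each probe by calling $\Open(\cdot,1)$ on both endpoints. The names and the agreement bits are auxiliary. Use the same coins and the same auxiliary randomness in both worlds. By Claim~\ref{clm:local}, the two executions are identical unless some coin $s_e^k$ is read and equals $1$. We bound the probability of this event in either one of the worlds.

Call the pair $(v,j)$ \emph{live} if $\Open(v,j)$ reaches step~3. If $(v,j)$ is live, then so is $(v,i)$ for every $i\le j$. Over the whole execution, let
\begin{itemize}
\item $O_j$ be the number of coins $g_v^j$ that are read,
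\item $A_j$ be the number of live pairs $(v,j)$, and
\item $Z_j$ be the number of coins $s_e^j$ that are read and equal $1$.
\end{itemize}
Index the vertices and edges by their order of creation. The execution does not depend on a coin before reading it, so the event that a coin is read is independent of its value. This holds even though the probes are adaptive. For $j\ge2$, the pair $(v,j)$ is live exactly when $g_v^j$ is read and equals $0$. Each live pair $(v,j)$ reads at most one coin $s_e^j$, and these coins are read nowhere else. Therefore
\begin{equation}\label{eq:coins}
\E[A_j]=(1-\gamma)\,\E[O_j]\qquad\text{and}\qquad\E[Z_j]\le\theta\,\E[A_j]\le\theta\,\E[O_j]\qquad(j\ge2).
\end{equation}
There are at most $q$ edges, so we also have $\E[Z_1]\le\theta q$.

Now suppose $g_u^j$ is read, where $j\ge2$. Probes make calls only at level $1$. So some live pair $(v,i)$, with $v$ a child of $u$, called $\Open(u,i')$ in step~3 with $i'\ge j$. If $i\ge j$, then $(v,j)$ is live. Otherwise $i=j-1$ and $i'=j$, so the coin $s_e^{j-1}$ of the edge between $u$ and $v$ was read and equals $1$. Different vertices have different children, and hence
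\[
O_j\le A_j+Z_{j-1}.
\]
Taking expectations and using \eqref{eq:coins} gives $\gamma\,\E[O_j]\le\E[Z_{j-1}]$. It follows that
\[
\E[Z_j]\le\frac\theta\gamma\,\E[Z_{j-1}]=\frac12\,\E[Z_{j-1}].
\]
Thus $\Pr[Z_k\ge1]\le\theta q\,2^{-(k-1)}\le q2^{-k}$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:indist}]
Let $Q\le2^{k/(2C)}$. The algorithm $\mathcal B$ of Claim~\ref{clm:ideal} makes $q=O(k^52^{k/2})$ probes. By Claims~\ref{clm:ideal}, \ref{clm:forest}, and~\ref{clm:coupling}, the acceptance probabilities in the two worlds differ by at most
\[
2DC(15Q)^C2^{-k}+\frac{4q^2}N+q2^{-k}=O\big(k^52^{-k/2}\big)=o(1).\qedhere
\]
\end{proof}

\section{Unateness Lower Bound}\label{sec:unate}

The lower bound extends to unateness once we force the orientation of every variable.

\begin{theorem}\label{thm:unate}
For all sufficiently large $n$ and all sufficiently small $\epsilon>0$, any adaptive algorithm that estimates the distance of $f:\bits^n\to\bits$ to unateness within $\pm\epsilon$, with probability at least $2/3$, requires $2^{\Omega(\min\{n,\ \epsilon^{-1/12}\})}$ queries.
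\end{theorem}
\begin{proof}
Let $f$ be a function of $n_k$ variables. Take an antichain code $a_0,a_1,\dots,a_{n_k}\in\bits^r$ with $2^r=O(k\log k)$, and define
\[
h(a,z)=\begin{cases}
f(z)&\text{if }a=a_0,\\
z_i&\text{if }a=a_i\text{ for some }i\ge1,\\
\mathbf 1\big[\,|a|>\lfloor r/2\rfloor\,\big]&\text{otherwise.}
\end{cases}
\]
We claim that the distance of $h$ to unateness is exactly $2^{-r}\dist(f)$. Replacing $f$ by a closest monotone function makes $h$ monotone, which gives the upper bound.

For the lower bound, let $g$ be unate. If $g$ is non-decreasing in every $z_i$, then $g(a_0,\cdot)$ is monotone, and it differs from $f$ on at least a $\dist(f)$ fraction of inputs. Otherwise $g$ is non-increasing in some $z_i$. Then $g(a_i,\cdot)$ differs from $z_i$ on at least half of the inputs, and $\frac12\ge\dist(f)$.

A query to $h$ costs at most one query to $f$. So Lemma~\ref{lem:main} holds for unateness with $n_k+r\le3k$ variables and a gap of $\Omega(k^{-11}\log^{-4}k)\ge k^{-12}$. We conclude as in the proof of Theorem~\ref{thm:main}, with $k=\lfloor\min\{n/3,(3\epsilon)^{-1/12}\}\rfloor$.
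\end{proof}

\section{Application to Local Correction}\label{sec:corrector}

Local computation algorithms that correct a function to a nearby monotone one are a main tool in the proper learning of monotone functions \cite{LRV,LV}. We show that nearly optimal correction is expensive even with adaptivity.

An \emph{$\epsilon$-optimal local corrector} is given a random seed and query access to $f$. On input $z$, it outputs a bit $g(z)$ that depends only on $z$, $f$, and the seed. With probability at least $3/4$ over the seed, $g$ must be monotone and differ from $f$ on at most a $\dist(f)+\epsilon$ fraction of inputs.

\begin{theorem}\label{thm:corrector}
For all sufficiently large $n$ and all sufficiently small $\epsilon>0$, any $\epsilon$-optimal local corrector makes $2^{\Omega(\min\{n,\ \epsilon^{-1/11}\})}$ queries to $f$ per output bit in the worst case.
\end{theorem}
\begin{proof}
Let $\epsilon'=\max\{\epsilon,n^{-11}\}$ and $m=(\epsilon')^{-1/11}=\min\{n,\epsilon^{-1/11}\}$. Suppose the corrector makes at most $Q$ queries per output bit. For a good seed, the distance between $f$ and $g$ lies in $[\dist(f),\dist(f)+\epsilon']$. Comparing $f$ and $g$ on $O(1/\epsilon'^2)=O(m^{22})$ random inputs estimates this distance within $\pm\epsilon'$, with probability at least $11/12$. We thus estimate $\dist(f)$ within $\pm2\epsilon'$, with probability at least $2/3$, using $O(m^{22}(Q+1))$ queries. By Theorem~\ref{thm:main}, this number is $2^{\Omega(m)}$, and so $Q=2^{\Omega(m)}$.
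\end{proof}

\appendix
\section{Omitted Proofs of Section~\ref{sec:prelim}}\label{app}

\begin{proof}[Proof of Claim~\ref{clm:subdivide}]
By induction, it suffices to replace an edge $uv$ by a path $u,a,b,v$ and show that $\mu$ grows by exactly one. A matching of the old graph gains an edge, either by adding $ab$ or by exchanging $uv$ for $ua$ and $bv$. Conversely, take a matching of the new graph. If it contains both $ua$ and $bv$, exchange them for $uv$. Otherwise it contains at most one of the three new edges, and we drop that edge. In both cases we obtain a matching of the old graph and lose at most one edge.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:pad}]
Let $f'(z,z')=f(z)$. A monotone function of $z$ is also a monotone function of $(z,z')$, so $\dist(f')\le\dist(f)$. If $g$ is monotone in $(z,z')$, then every restriction $g(\cdot,z')$ is monotone, and so it differs from $f$ on at least a $\dist(f)$ fraction of inputs. Averaging over $z'$ gives $\dist(f')\ge\dist(f)$. The same argument applies to unate functions.
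\end{proof}

\end{document}
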